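\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ddbar}{\partial\bar\partial}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Smooth Approximation for the Monge--Amp\`ere Equation]{Smooth Approximation for the Homogeneous Complex Monge--Amp\`ere Equation on Pseudoconvex Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every continuous plurisubharmonic solution of $(i\ddbar u)^n=0$ on a Stein manifold is, on compact sets, a uniform limit of $C^\infty$ solutions. Near every point, the approximants are harmonic along a nonsingular holomorphic foliation. The same holds for metrics on a positive line bundle. For the Dirichlet problem on a strictly pseudoconvex domain, we show (i) that the solution is smooth up to the boundary for a dense set of continuous data and (ii) that for a dense $G_\delta$ set of data it is not harmonic on any analytic disc.
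\end{abstract}
\maketitle

\section{Introduction}

The aim of this paper is to show that the weak solutions of the homogeneous complex Monge--Amp\`ere equation are exactly the limits of its classical solutions. The usual regularizations of a plurisubharmonic function do not preserve the equation, and the Dirichlet problem with smooth data need not have a smooth solution. We therefore build the approximants directly. The idea is to find a single complex curve, dense at a small scale, on which the given solution is almost harmonic. The nonlinear problem then reduces to linear problems on that curve.

Let $\Omega\subset\C^n$ be a domain, $n\geq2$. A plurisubharmonic function $u$ on $\Omega$ is \emph{maximal} if, for every open $G\Subset\Omega$ and every upper semicontinuous $w$ on $\overline G$ that is plurisubharmonic in $G$, the inequality $w\leq u$ on $\partial G$ implies $w\leq u$ in $G$. For continuous $u$ this is equivalent to
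\begin{equation}\label{eq:HCMA}
  (i\ddbar u)^n=0
\end{equation}
in the sense of Bedford and Taylor. If $\Omega$ is bounded and strictly pseudoconvex, each $g\in C(\partial\Omega)$ has a unique extension $u_g\in C(\overline\Omega)$ that is maximal in $\Omega$ (see \cite{BeTa76} or \cite{Kli91}). Even for real analytic data, $u_g$ may fail to be $C^2$ \cite{GaSi80,BeFo79}.

If $u$ is harmonic along the leaves of a foliation by complex curves, then $u$ is maximal. Bedford and Kalka \cite{BeKa77} proved a converse for $C^3$ solutions whose complex Hessian has constant rank. Without regularity the converse fails: Dujardin \cite{Duj10} constructed $C^{1,\alpha}$ solutions in $\C^2$ for which the support of $i\ddbar u$ contains no analytic disc (see also Section 1.1 of \cite{DGZ16}). Yang and You \cite{YaYo26} study $C^2$ solutions, and give a smooth solution on a bidisc for which $i\ddbar u$ is not uniformly laminar. For general solutions, one has Poletsky's discs, along which $u$ is only approximately harmonic \cite{Pol93}.

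It is natural to ask whether the smooth foliated solutions are at least dense. Sadullaev \cite{Sad81} showed that maximal functions are decreasing limits of continuous ones, but these come from the Dirichlet problem and need not be smooth. Bishop's special polyhedra \cite{Bis61} lead to approximants $\frac1k\max_{j\leq n}\log\abs{f_j}$ with $f_j$ holomorphic. These solve \eqref{eq:HCMA} except at the common zeros of the $f_j$, where they have poles. For Green functions of compact sets, Nivoche \cite{Niv06} controls the location of almost all of these zeros. Bloom, Levenberg, and Lyubarskii \cite{BLL08} control all of them for circled sets in $\C^2$, by a reduction to one variable.

We answer the question for all solutions and in all dimensions, using only the following local models.

\begin{defn}\label{defn:elementary}
A function $v$ is \emph{elementary} if near every point there are holomorphic coordinates $z_1,\ldots,z_n$, a pluriharmonic function $h$, and a $C^\infty$ convex function $w$ such that
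\[
  v=h+w(\re z_1,\ldots,\re z_{n-1}).
\]
\end{defn}

An elementary function is smooth and plurisubharmonic. It is harmonic along the discs on which $z_1,\ldots,z_{n-1}$ are constant, so it solves \eqref{eq:HCMA}. The definition also applies to the weights of a metric on a line bundle (see Section \ref{sec:notation}). Recall that a manifold is \emph{weakly pseudoconvex} if it has a smooth plurisubharmonic exhaustion function. Our main result is the following.

\begin{thm}\label{thm:main1}
Let $X$ be a weakly pseudoconvex manifold of dimension $n\geq2$, and let $u$ be a continuous plurisubharmonic weight on a positive line bundle $L\to X$. Let $D\Subset X$ be open, and let $E\subset D$ be a compact set disjoint from the support of $(i\ddbar u)^n$. Then $u$ is a uniform limit on $D$ of $C^\infty$ plurisubharmonic weights that are elementary in a neighborhood of $E$.
\end{thm}

There are two main cases. When $X$ is Stein and $L$ is trivial, this is a statement about functions. When $X$ is projective we may take $D=X$. A continuous semipositive metric can then be smoothed while its Monge--Amp\`ere measure stays in any given neighborhood of the original support.

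For functions that are not assumed continuous or bounded, we obtain a characterization.

\begin{thm}\label{thm:main2}
A plurisubharmonic function on a pseudoconvex domain $\Omega\subset\C^n$ is maximal if and only if, on every relatively compact open subset of $\Omega$, it is the limit of a decreasing sequence of elementary functions.
\end{thm}

For elementary $v$, the current $(i\ddbar v)^{n-1}$ is locally an average of disjoint parallel discs. Thus, for every continuous solution $u$, including those of \cite{Duj10}, the current $(i\ddbar u)^{n-1}$ is locally a limit of smooth uniformly laminar currents. The discs in our construction become very small, however, and this has the opposite consequence for a typical solution.

\begin{thm}\label{thm:main3}
Let $\Omega\subset\C^n$, $n\geq 2$, be a bounded strictly pseudoconvex domain with smooth boundary.
\begin{enumerate}
  \item\label{item:smooth} For a dense set of $g\in C(\partial\Omega)$, the solution $u_g$ extends to an elementary function near $\overline\Omega$. In particular, $u_g\in C^\infty(\overline\Omega)$.
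  \item\label{item:generic} For a dense $G_\delta$ set of $g\in C(\partial\Omega)$, there is no nonconstant holomorphic map $f$ from the unit disc to $\Omega$ such that $u_g\circ f$ is harmonic.
\end{enumerate}
\end{thm}

The solutions in \eqref{item:generic} are only known to be continuous, but they have no harmonic disc anywhere in $\Omega$. We do not claim that our smooth approximants have constant rank, or that their local foliations fit together into a global one. The proof uses global holomorphic sections, so it does not address manifolds without pseudoconvexity or transcendental K\"ahler classes.

\section{Notation and Preliminary Results}\label{sec:notation}

A \emph{weight} $\varphi$ on $L$ assigns a function to each local holomorphic frame in such a way that $\abs{s}e^{-\varphi}$ is independent of the frame for every section $s$. The difference of two weights is a function. If $s$ is a holomorphic section of $L^k$, then $\frac1k\log\abs{s}$ is a weight on $L$, pluriharmonic where $s\neq0$. A constant is \emph{universal} if it depends only on $n$. We write $\Delta_r$ for the disc of radius $r$ in $\C$.

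Let $\mathcal M_\eps(t_1,\ldots,t_l)$ be the regularized maximum, obtained by convolving $\max_jt_j$ in each variable with a smooth even probability density supported in $[-\eps/2,\eps/2]$. It is smooth, convex, and nondecreasing, and it lies between $\max_jt_j$ and $\max_jt_j+\eps$. It commutes with adding the same constant to all variables. Any variable with $t_j<\max_it_i-\eps$ can be omitted, and $\mathcal M_\eps(t)=t$ when $l=1$.

We use H\"ormander's theorem in the following form \cite[Chapter VIII]{Dem}. Let $(Y,\omega_Y)$ be a weakly pseudoconvex K\"ahler manifold, and let $F$ be a hermitian line bundle such that $F\otimes K_Y^{-1}$ has curvature at least $\omega_Y$. Then every $\dbar$-closed $F$-valued $(0,1)$-form $\alpha$ in $L^2$ equals $\dbar w$ for some $w$ with $\Vert w\Vert_{L^2}\leq\Vert\alpha\Vert_{L^2}$.

Until the end of Section \ref{sec:extension}, we fix the following data. The set $M\subset X$ is a compact sublevel set of a plurisubharmonic exhaustion function, with smooth or empty boundary. Its interior $M^\circ$ is weakly pseudoconvex. The weight $\varphi$ is smooth and strictly plurisubharmonic on $M$, and $\omega=i\ddbar\varphi$. For an integer $k$, distances and derivatives are measured in the metric $k\omega$, and $\abs{s}_k=\abs{s}e^{-k\varphi}$ for sections of $L^k$. All statements are for sufficiently large $k$, where the threshold may depend on all of the data.

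At each point $x$ of a compact subset of $M^\circ$, there are coordinates $z$ and a frame of $L$ in which $\varphi=\abs z^2+O(\abs z^3)$, with bounds uniform in $x$. We call this frame, together with the coordinates $\zeta=\sqrt k\,z$, a \emph{model chart} at $x$. In a model chart,
\[
  k\varphi=\abs\zeta^2+O(k^{-1/2}\abs\zeta^3),
\]
and $k\varphi\to\abs\zeta^2$ with all derivatives on bounded sets. The Chern connection is $\nabla s=ds-2k(\partial\varphi)s$, so $\nabla=d$ at the center.

For a matrix with rows $a_1,\ldots,a_j$, let $\nu$ denote the minimum of $\abs{\sum c_ia_i}$ over unit vectors $c$. Sections with the first two properties below were constructed by Donaldson \cite{Don96} and Auroux \cite{Aur97}. We need constants that do not depend on $\varphi$, so we include a proof.

\begin{prop}\label{prop:transverse}
There are universal constants $A\geq1$ and $0<\eta<1$ with the following property. For every compact $K\subset M^\circ$ and all large $k$, there are holomorphic sections $p_1,\ldots,p_{n-1}$ of $L^k$ on $M^\circ$ such that, with $P_j=(p_1,\ldots,p_j)$,
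\begin{enumerate}
  \item\label{item:bounded} $\abs{P_{n-1}}_k\leq A$ on $K$.
  \item\label{item:transverse} $\max\set{\abs{P_j}_k,\nu(\nabla P_j)}\geq\eta$ on $K$ for $1\leq j\leq n-1$.
  \item\label{item:lines} In a model chart at any $x\in K$, we have $\max_{0\leq l\leq2n}\abs{\partial_e^lp_1(0)}\geq\eta$ for every unit vector $e\in\C^n$.
\end{enumerate}
\end{prop}

\begin{proof}
All constants $C$ in this proof are universal. Let $\Lambda$ be a maximal $1$-separated subset of $K$. A ball of radius $R\leq k^{1/4}$ contains at most $C(1+R)^{2n}$ points of $\Lambda$. Let $\vartheta$ be a cutoff function equal to $1$ on the unit ball of $\C^n$ and supported in the ball of radius $2$. For $y\in\Lambda$ and a multi-index $I$ with $\abs I\leq2n$, define $\sigma_{y,I}=\vartheta(k^{-1/8}\zeta)\zeta^I$ in a model chart at $y$. This section and its covariant derivatives of order at most $2n+1$ are bounded by $Ce^{-\dist(\cdot,y)^2/2}$. Set
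\[
  s_j=\sum_{y,I}c_{j,y,I}\,\sigma_{y,I},
\]
where the coefficients are independent and uniformly distributed in the unit disc.

For every choice of coefficients, $\abs{s_j}_k\leq C$. Moreover, $\dbar s_j$ and its derivatives decay faster than any power of $k$. By H\"ormander's theorem and interior elliptic estimates, there is a holomorphic section $p_j$ such that $p_j-s_j$ and its derivatives have the same decay on compact subsets of $M^\circ$. This proves \eqref{item:bounded}.

Let $R$ be large and put $s=e^{-R}$. For $y\in\Lambda$, let $q_j$ be the part of the sum $s_j$ coming from points within distance $R$ of $y$. Write it in the model chart at $y$, and let $Q_j=(q_1,\ldots,q_j)$. On the ball $\abs\zeta\leq3$, the function $q_j$ is holomorphic with universally bounded $C^{2n+1}$ norm. It differs from $s_j$ by at most $Ce^{-R^2/8}$ in that norm. Let $B_y$ be the event that one of the following holds at some point with $\abs\zeta\leq2$:
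\begin{itemize}
  \item[(a)] $\abs{Q_j}\leq s$ and $\nu(dQ_j)\leq s$ for some $j$.
  \item[(b)] $\abs{\partial_e^lq_1}\leq s$ for some unit vector $e$ and all $0\leq l\leq2n$.
\end{itemize}

Condition on all coefficients except those attached to $y$. The $2n$-jet of $Q_{n-1}$ at a fixed point then has universally bounded density and support. If a $j\times n$ matrix has $\nu\leq Cs$, one of its rows is within $Cs$ of the span of the others. Hence the probability that (a) holds at a fixed point, with $Cs$ in place of $s$, is at most $Cs^{2j}s^{2(n-j+1)}=Cs^{2n+2}$. The corresponding probability for (b), at a fixed pair $(\zeta,e)$, is at most $Cs^{4n+2}$. It suffices to test (a) on a net of $Cs^{-2n}$ points and (b) on a net of $Cs^{-4n}$ pairs. Therefore $B_y$ has probability at most $Cs^2$.

The event $B_y$ is independent of the family of all $B_{y'}$ with $\dist(y,y')>2R$. The Lov\'asz local lemma \cite{ErLo75} states that finitely many events can be avoided simultaneously if each has probability at most $1/(4N)$ and each is independent of a family containing all but at most $N$ of the others. Here $N\leq CR^{2n}$. Fix a universal $R$ so large that the lemma applies and $Ce^{-R^2/8}\leq s/4$, and choose coefficients for which no $B_y$ occurs.

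For these coefficients, (a) and (b) both fail for the $p_j$, with $s/2$ in place of $s$. Every $x\in K$ is within distance $1$ of some $y\in\Lambda$. Up to errors that tend to zero, the model charts at $x$ and $y$ differ by an affine isometry and a change of frame. The change of frame and its inverse have universally bounded derivatives. Thus \eqref{item:transverse} and \eqref{item:lines} hold with a universal $\eta$.
\end{proof}

\section{The Estimate on the Curve}\label{sec:curve}

Fix open sets $G_0\Subset G_1\Subset M^\circ$, and apply Proposition \ref{prop:transverse} to a compact neighborhood $K$ of $\overline G_1$. Put
\[
  P=P_{n-1},\qquad\Gamma=\set{x\in K^\circ:P(x)=0},\qquad\Gamma_1=\Gamma\cap G_1.
\]
Then $\Gamma$ is a smooth complex curve.

For $x\in\Gamma\cap\overline G_1$, rotate the model chart so that $T_x\Gamma$ is the $\zeta_n$-axis. By the inverse function theorem and Cauchy's estimates, there is a universal $r>0$ such that
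\[
  (w,t)=(P,\zeta_n)
\]
maps a neighborhood $V_x\subset\set{\abs\zeta<1}$ of $x$ biholomorphically onto $\Delta_r^n$. This map and its inverse have universally bounded derivatives of each order, and $V_x$ contains a ball about $x$ of universal radius. We have $\Gamma\cap V_x=\set{w=0}$, and we let $\gamma_x:\Delta_r\to\Gamma$ be the parametrization by $t$. In particular, the curvature of $\Gamma_1$ in the metric $k\omega$ is universally bounded, and its area is $O(k^n)$.

Our first lemma says that no piece of $\Gamma$ of unit size is close to a hyperplane.

\begin{lem}\label{lem:bending}
There is a universal $\kappa>0$ such that, for large $k$,
\[
  \max_{\abs t\leq r/4}\abs{(\ell\circ\gamma_x)'(t)}\geq\kappa
\]
for every $x\in\Gamma\cap\overline G_1$ and every linear form $\ell(\zeta)$ of norm one.
\end{lem}

\begin{proof}
Let $\mathcal K$ be the set of entire maps $F:\C^n\to\C^{n-1}$ such that $F(0)=0$, $\partial_{\zeta_n}F(0)=0$, and
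\[
  \abs F\leq Ae^{\abs\zeta^2},\qquad\max\set{\abs F,\nu\big(dF-2F\,\partial\abs\zeta^2\big)}\geq\eta e^{\abs\zeta^2}.
\]
This set is compact and depends only on $n$. As $k\to\infty$, any sequence of the maps $P$, written in the charts above, has a subsequence converging to an element of $\mathcal K$. Each $F\in\mathcal K$ has a parametrization $\gamma$ as above, and $\gamma$ depends continuously on the map. By compactness, it suffices to show that $\ell\circ\gamma$ is never constant for $F\in\mathcal K$.

Suppose that it is constant. Then $\ell$ vanishes on the connected component $Z$ of the smooth curve $\set{F=0}$ through the origin. Along $Z$, we can write $d\ell=\sum b_j\,dF_j$ with unique holomorphic coefficients $b_j$. They satisfy
\[
  \abs b\leq\eta^{-1}e^{-\abs\zeta^2}.
\]
Since $Z$ is closed in $\C^n$ and unbounded, the maximum principle gives $b=0$. This contradicts $d\ell\neq0$.
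\end{proof}

We now use the degeneracy of the equation. One small eigenvalue of $\omega$ is enough, because Lemma \ref{lem:bending} forces every piece of $\Gamma$ to detect it.

\begin{prop}\label{prop:harmonic}
There is a universal $c_0>0$ with the following property. Let $0<\eps<1$, and let $\varphi_1$ be a smooth strictly plurisubharmonic weight on $M$ with $0\leq\varphi-\varphi_1\leq1$. Suppose that at every point of $\overline G_1$, the smallest eigenvalue of $\omega$ with respect to $\omega_1=i\ddbar\varphi_1$ is at most $c_0\eps$. Then, for large $k$, there is a harmonic weight $h$ on $L|_{\Gamma_1}$ such that
\begin{equation}\label{eq:harmonic}
  \varphi\leq h\leq\varphi+2\eps.
\end{equation}
\end{prop}

\begin{proof}
Let $x\in\Gamma\cap\overline G_1$. In the model chart at $x$, the hypothesis gives a linear form $\ell$ of norm one with $k\omega_1\geq(c_0\eps)^{-1}i\,d\ell\wedge d\bar\ell$ at the origin. For large $k$, half of this bound holds on the unit ball, uniformly in $x$. By Lemma \ref{lem:bending} and Cauchy's estimates, there are universal constants $c_1>0$ and $0<\rho<r/8$, and a point $t_x$ with $\abs{t_x}\leq r/4$, such that
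\begin{equation}\label{eq:good_disc}
  \omega_1|_\Gamma\geq\frac{c_1}{c_0\eps}\,\omega|_\Gamma\quad\text{on }S_x=\gamma_x(\set{\abs{t-t_x}\leq\rho}).
\end{equation}

We spread this gain over the whole curve with a bounded correction. Put $R=5r/8$, fix an integer $N>R^2/\rho^2$, and let
\[
  b_x(\gamma_x(t))=\big(R^2-\abs{t-t_x}^2\big)_+^N.
\]
Extended by zero, $b_x$ is a $C^2$ function on $\Gamma$. Its Laplacian in $t$ is
\[
  4N\big(R^2-\abs{t-t_x}^2\big)_+^{N-2}\big(N\abs{t-t_x}^2-R^2\big).
\]
This is nonnegative outside $S_x$, and it has a positive universal lower bound on $\gamma_x(\Delta_{r/4})\setminus S_x$.

Let $x$ run over a maximal separated subset of $\Gamma\cap\overline G_1$, with a small universal separation. Then the discs $\gamma_x(\Delta_{r/4})$ cover $\Gamma_1$, and the supports of the $b_x$ have universally bounded overlap. A universal multiple $b$ of $\sum b_x$ therefore satisfies, for a universal $C_1$,
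\[
  0\leq b\leq C_1,\qquad i\ddbar b\geq-C_1k\omega\ \text{ on }\Gamma_1,\qquad i\ddbar b\geq2k\omega\ \text{ on }\Gamma_1\setminus\bigcup S_x.
\]

Consider the weight
\[
  \psi=\varphi+\eps(\varphi-\varphi_1)+\frac{C_1-b}k
\]
on $\Gamma_1$. For large $k$, we have $\varphi\leq\psi\leq\varphi+2\eps$ and
\[
  i\ddbar\psi\leq2\omega-\eps\omega_1-\frac1k\,i\ddbar b.
\]
The right side is nonpositive outside $\bigcup S_x$. By \eqref{eq:good_disc}, it is also nonpositive on $\bigcup S_x$ if we take $c_0=c_1/(2+C_1)$. Thus the subharmonic weight $\varphi$ lies below the superharmonic weight $\psi$. By Perron's method, the supremum $h$ of all subharmonic weights below $\psi$ is harmonic, and it satisfies \eqref{eq:harmonic}.
\end{proof}

\begin{rem}\label{rem:Stein}
The function $\varphi-h$ satisfies $i\ddbar(\varphi-h)=\omega$ on $\Gamma_1$. Hence $\Gamma_1$ has no compact component, so it is Stein.
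\end{rem}

\section{Extension from the Curve}\label{sec:extension}

In this section we assume the hypotheses of Proposition \ref{prop:harmonic}. We will extend $h$ to a tube about $\Gamma$ of width $e^{-a\eps k}$, where $a$ is universal. Powers of $k$ are harmless at this scale.

Since $L$ is positive, there are an integer $m$ and holomorphic sections $e_0,\ldots,e_N$ of $L^m$ that have no common zero near $\overline G_1$ and define an immersion into $\mathbb P^N$ there. They are independent of $k$. On $\Gamma_1$, the Wronskians $e_{ij}=e_i\,de_j-e_j\,de_i$ are sections of $K_\Gamma\otimes L^{2m}$ without common zero. We give these bundles the metrics induced by $\varphi$ and $k\omega$.

\begin{lem}\label{lem:corona}
There are holomorphic sections $g_i$ of $L^{-m}$ and $g_{ij}$ of $K_\Gamma^{-1}\otimes L^{-2m}$ on $\Gamma_1$ such that
\[
  \sum g_ie_i=1\quad\text{and}\quad\sum g_{ij}e_{ij}=1.
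\]
On any fixed compact subset of $G_1$, their norms are at most $e^{C_2\eps k}$ for large $k$, where $C_2\geq1$ is universal.
\end{lem}

\begin{proof}
We follow H\"ormander's Koszul complex argument \cite{Hor67}. Let $f=(f_i)$ be either family of sections, and let $F$ be the corresponding bundle. The smooth sections $\phi_i=\bar f_i/\abs f^2$ of $F^{-1}$ satisfy $\sum\phi_if_i=1$. Both $\phi_i$ and $\dbar\phi_i$ are bounded by a power of $k$.

The curvature of $F^{-2}\otimes K_\Gamma^{-1}$ is at least $-Ck\omega$, with $C$ universal. By Remark \ref{rem:Stein}, multiplying the squared norm by $e^{-(C+1)k(\varphi-h)}$ raises the curvature to at least $k\omega$. By \eqref{eq:harmonic}, this factor lies between $1$ and $e^{2(C+1)\eps k}$. H\"ormander's theorem therefore gives solutions of $\dbar w_{ij}=\phi_j\dbar\phi_i$ whose $L^2$ norms are at most $e^{(C+2)\eps k}$.

The sections $\phi_i-\sum_j(w_{ij}-w_{ji})f_j$ are holomorphic and satisfy the required identity. The pointwise bounds follow from the mean value inequality on the discs $\gamma_x(\Delta_r)$.
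\end{proof}

Fix an open set $G'$ with $G_0\Subset G'\Subset G_1$. Put $a=3C_2$ and
\[
  T=\set{z\in G':\abs{P(z)}_k<e^{-a\eps k}}.
\]

\begin{lem}\label{lem:tube}
For large $k$, there is a pluriharmonic weight $H$ on $L|_T$ with $\abs{H-\varphi}\leq3\eps$.
\end{lem}

\begin{proof}
For $y\in\Gamma_1$ and $z\in G_1$, define
\[
  \mu(y,z)=\sum g_i(y)e_i(z),\qquad\lambda(y,z)=\sum g_{ij}(y)\big(e_i(y)e_j(z)-e_j(y)e_i(z)\big).
\]
These take values in $L_y^{-m}\otimes L_z^m$ and $T_y\Gamma\otimes L_y^{-m}\otimes L_z^m$, respectively.

Write $Q=e^{C_2\eps k}$, and let $z\in T$. By Proposition \ref{prop:transverse} and the implicit function theorem, there is a point $x\in\Gamma$ with $\dist(x,z)=O(Q^{-3})$. We use the coordinates $(w,t)$ on $V_x$, the frame of the model chart, and the frame $\partial_t$ of $T\Gamma$. Write $z=(w,t)$ and $y=(0,s)$. At $z=y$ we have $\lambda=0$ and $\partial_t\lambda=\sum g_{ij}e_{ij}=1$. Lemma \ref{lem:corona} and Cauchy's estimates give
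\[
  \lambda(y,z)=t-s+O(Q\abs{t-s}^2)+O(Q\abs w),\qquad\abs w=O(Q^{-3}).
\]
By Rouch\'e's theorem, $\lambda(\cdot,z)$ has exactly one zero in $\abs{s-t}<Q^{-5/4}$. This zero is simple and satisfies $\abs{s-t}=O(Q^{-2})$.

There is therefore a unique point $\pi(z)\in\Gamma$ within distance $Q^{-3/2}$ of $z$ such that $\lambda(\pi(z),z)=0$. This description does not involve the chart, so it defines a holomorphic map $\pi:T\to\Gamma_1$. Since $\mu(y,y)=1$, we have $\mu(\pi(z),z)=1+O(Q^{-1})$ in the frame above. Set
\[
  H(z)=h(\pi(z))+\frac1m\log\abs{\mu(\pi(z),z)}.
\]
The dependence on the frame at $\pi(z)$ cancels, so $H$ is a weight on $L|_T$. It is pluriharmonic. In the model chart, $\varphi=O(1/k)$ on $V_x$, so \eqref{eq:harmonic} gives $\abs{H-\varphi}\leq2\eps+o(1)$.
\end{proof}

We now have $n$ weights, each pluriharmonic where it is defined and finite. We take their maximum after lowering them by different amounts. The shifts ensure that the corners of the maximum are transverse.

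\begin{prop}\label{prop:elementary}
There is a universal $C_0$ such that, for large $k$, there is an elementary weight $v_k$ on $G_0$ with $\abs{v_k-\varphi}\leq C_0\eps$. Moreover, $v_k=\frac1k\log\abs{p_1}$ wherever $\abs{p_1}_k\geq e^{-\eps k}$.
\end{prop}

\begin{proof}
Let $\tau=(a+7)\eps$, and define
\[
  u_j=\frac1k\log\abs{p_j}-(j-1)\tau\quad(1\leq j\leq n-1),\qquad u_n=H-(n-1)\tau,
\]
with $u_n=-\infty$ outside $T$. Set
\[
  v_k=\mathcal M_\eps(u_1,\ldots,u_n)\quad\text{on }G_0.
\]
We have $u_1\leq\varphi+\eps$ and $u_j\leq\varphi-4\eps$ for $j\geq2$. This gives $v_k\leq\varphi+2\eps$, as well as the last assertion. On $T$ we have $u_n\geq\varphi-n\tau$. Outside $T$, some $j<n$ has $\abs{p_j}_k\geq e^{-(a+1)\eps k}$, so that $u_j\geq\varphi-n\tau$. Hence we may take $C_0=n(a+7)$.

Call an index $j$ \emph{active} at $z$ if $u_j(z)\geq\max_iu_i(z)-\eps$. If $n$ is active, then $\frac1k\log\abs{p_i}_k\leq4\eps-\tau$ for all $i<n$, and so
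\begin{equation}\label{eq:deep}
  \abs{P(z)}_k\leq e^{-(a+2)\eps k}.
\end{equation}
In particular, $u_n$ can be omitted near $G_0\cap\partial T$. It follows that near any $z\in G_0$, the weight $v_k$ is the regularized maximum of those $u_i$ that are active at $z$. These are pluriharmonic near $z$.

Let $J$ be the set of indices active at $z$, and let $j=\max J$. For $i\in J\setminus\set j$, choose a holomorphic function $z_i$ near $z$ with $\re z_i=u_i-u_j$. Then
\[
  v_k=u_j+\mathcal M_\eps\big((\re z_i)_{i\in J\setminus\set j},0\big)
\]
near $z$. There are at most $n-1$ functions $z_i$. It remains to show that their differentials at $z$ are independent, for then they are part of a coordinate system. We work in a model chart at $z$.

Suppose first that $j<n$. For every $i<j$, the inequality $u_i\leq u_j+\eps$ gives $\abs{p_i/p_j}\leq e^{-\eps k}$ at $z$. Hence $\abs{P_{j-1}(z)}_k<\eta$. For active $i<j$, we have $p_i(z)\neq0$ and
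\[
  kp_i\,dz_i=dp_i-\frac{p_i}{p_j}\,dp_j=dp_i+O(e^{-\eps k})\quad\text{at }z.
\]

Now suppose that $j=n$. By \eqref{eq:deep}, we again have $\abs{P_{j-1}(z)}_k<\eta$, and $T$ contains the ball of radius $e^{-(a+1)\eps k}$ about $z$. The pluriharmonic function $H$ is bounded by $4$ on this ball, so $\abs{\partial H(z)}=O(e^{(a+1)\eps k})$. Using \eqref{eq:deep} once more, for active $i<n$ we find
\[
  kp_i\,dz_i=dp_i-2kp_i\,\partial H=dp_i+O(ke^{-\eps k})\quad\text{at }z.
\]

If $j=1$ there is nothing to prove. Otherwise, in both cases Proposition \ref{prop:transverse} gives $\nu(dP_{j-1}(z))\geq\eta$. The error terms tend to zero uniformly in $z$, so the $dz_i$ are independent for large $k$.
\end{proof}

\section{Proofs of the Main Results}\label{sec:proofs}

To apply Proposition \ref{prop:elementary}, we need a smooth strictly plurisubharmonic approximation of $u$ with one very small eigenvalue. We obtain it from Berman's regularization of envelopes \cite{Ber19}, using the following existence theorem. Let $\varphi_1$ be a smooth strictly plurisubharmonic weight on $M$, let $\chi\geq0$ be smooth, and let $\beta>0$. Then there is a smooth strictly plurisubharmonic weight $\varphi$ on $M$ with
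\begin{equation}\label{eq:beta}
  (i\ddbar\varphi)^n=e^{\beta(\varphi-\varphi_1-\chi)}(i\ddbar\varphi_1)^n,\qquad\varphi=\varphi_1\text{ on }\partial M.
\end{equation}
When $\partial M$ is empty, this is due to Aubin and Yau \cite{Aub78,Yau78}. Otherwise it follows from Theorem 1.1 of \cite{GuLi10}, which solves the nondegenerate Dirichlet problem whenever a subsolution with the same boundary values exists. Here $\varphi_1$ is such a subsolution.

\begin{proof}[Proof of Theorem \ref{thm:main1}]
We may assume that $X$ is connected. Choose $M$ with $\overline D\subset M^\circ$, and let $0<\eps_0<1/6$. Take a convex combination of $u$ with a small multiple of a smooth positive weight, and apply Richberg's theorem \cite{Ric68}. This gives a smooth strictly plurisubharmonic weight $\varphi_1$ with $\abs{\varphi_1-u}\leq\eps_0$ on $M$. Put $\omega_1=i\ddbar\varphi_1$.

Choose a smoothly bounded open set $G$ with $E\subset G\Subset D$ on which $(i\ddbar u)^n=0$. If $X$ is compact, then $(i\ddbar u)^n$ has positive total mass, so $G\neq X$. Thus every component of $G$ has nonempty boundary. Let $\Psi\in C^\infty(\overline G)$ solve
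\[
  \operatorname{tr}_{\omega_1}i\ddbar\Psi=-n\text{ in }G,\qquad\Psi=0\text{ on }\partial G.
\]
Let $0\leq\theta\leq1$ be smooth on $M$, equal to $0$ near $E$, and equal to $1$ outside a compact subset of $G$. Fix $0<\alpha<\eps_0$ so small that
\[
  \varphi_2=\varphi_1+\alpha\big(\theta-\tfrac12\big)
\]
is plurisubharmonic. Choose a compact set $E'$ with $E\subset E'\subset G$ such that $\theta=1$ and $\Psi\leq\alpha/8$ on $G\setminus E'$. Finally, choose open sets with $E'\subset G_0\Subset G_1\Subset G$, and a nonnegative $\chi\in C_0^\infty(G)$ equal to $1$ on $\overline G_1$.

Let $\varphi$ solve \eqref{eq:beta}. Evaluating the equation at a minimum of $\varphi-\varphi_1$ and at a maximum of $\varphi-\varphi_1-\chi$, we find
\[
  \varphi_1\leq\varphi\leq\varphi_1+\chi+C/\beta,
\]
with $C$ independent of $\beta$. Take $\beta$ so large that $C/\beta\leq\alpha/8$. Then $\varphi\leq\varphi_1+\alpha/8$ outside $G$. The function $\varphi-\varphi_1-\Psi$ is subharmonic for $\omega_1$ in $G$, so it is at most $\alpha/8$ there. Therefore
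\begin{equation}\label{eq:collar}
  \varphi\leq\varphi_1+\alpha/4\quad\text{on }M\setminus E'.
\end{equation}

The function $\varphi-u$ has no local maximum in $G$. Indeed, in coordinates centered at such a point, $\varphi-c\abs z^2$ would be plurisubharmonic for small $c>0$. Comparing it with $u$ on a small ball would contradict the maximality of $u$. Hence $\varphi-u$ attains its maximum outside $G$, and
\begin{equation}\label{eq:close}
  \abs{\varphi-u}\leq2\eps_0,\qquad0\leq\varphi-\varphi_1\leq3\eps_0\leq\tfrac12\quad\text{on }M.
\end{equation}
By \eqref{eq:beta}, the smallest eigenvalue of $i\ddbar\varphi$ with respect to $\omega_1$ is at most $e^{-\beta/(2n)}$ on $\overline G_1$.

Now put $\eps=\alpha/(8C_0)$, and fix $\beta$ so large that also $e^{-\beta/(2n)}\leq c_0\eps$. This order of choices is possible because $c_0$ and $C_0$ do not depend on $\varphi$. For large $k$, Proposition \ref{prop:elementary} gives an elementary weight $v_k$ on $G_0$ with $\abs{v_k-\varphi}\leq\alpha/8$.

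Near $E$ we have $v_k\geq\varphi_2+3\alpha/8$. On $G_0\setminus E'$, \eqref{eq:collar} gives $v_k\leq\varphi_2-\alpha/8$. Consequently
\[
  v=\begin{cases}\mathcal M_{\alpha/16}(v_k,\varphi_2)&\text{on }G_0,\\ \varphi_2&\text{on }M\setminus E'\end{cases}
\]
is a well-defined smooth plurisubharmonic weight, and $v=v_k$ near $E$. By \eqref{eq:close}, $\abs{v-u}\leq3\eps_0$ on $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Elementary functions are maximal, and it is immediate from the definition that decreasing limits preserve maximality.

For the converse, we begin with Sadullaev's reduction to the continuous case \cite{Sad81}. Let $u$ be maximal, and let $E\subset\Omega$ be compact. Choose a smooth strictly pseudoconvex domain $\Omega'$ with $E\subset\Omega'\Subset\Omega$, and continuous functions $g_j$ decreasing to $u$ on $\partial\Omega'$. The solutions $u_{g_j}$ on $\Omega'$ decrease, and they dominate $u$. Their limit is upper semicontinuous on $\overline{\Omega'}$, plurisubharmonic in $\Omega'$, and equal to $u$ on $\partial\Omega'$. By maximality it equals $u$.

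Theorem \ref{thm:main1}, with $X=\Omega'$, gives elementary functions $w_j$ near $E$ with $\abs{w_j-u_{g_j}-3\cdot2^{-j}}<2^{-j}$ on $E$. These decrease to $u$ on $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main3}]
Let $\varrho$ be a strictly plurisubharmonic defining function for $\Omega$. For small $\delta>0$, put $\Omega_\delta=\set{\varrho<\delta}$. It suffices to approximate data $g$ that are restrictions of smooth functions on $\C^n$. Let $u$ solve the Dirichlet problem on $\Omega_\delta$ with boundary values $g$.

For a large constant $C$ independent of $\delta$, both functions $\pm g+C(\varrho-\delta)$ are plurisubharmonic. Hence $\abs{u-g}\leq C(\delta-\varrho)$, which equals $C\delta$ on $\partial\Omega$. Apply Theorem \ref{thm:main1} with $X=\Omega_\delta$ and $E=\overline\Omega$. The resulting function is elementary near $\overline\Omega$, so it is the solution on $\Omega$ for its own boundary values. These are as close to $g$ as we wish. This proves \eqref{item:smooth}.

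For \eqref{item:generic}, let $\mathcal F_l$ be the set of $g$ for which there is a holomorphic map $f:\Delta_1\to\Omega$ such that $u_g\circ f$ is harmonic, $\abs{f'(0)}\geq1/l$, and $\varrho\circ f\leq-1/l$. The map $g\mapsto u_g$ is an isometry for the uniform norms, so $\mathcal F_l$ is closed by Montel's theorem. If $u_g$ is harmonic on some nonconstant disc, restriction to a small subdisc shows that $g$ lies in some $\mathcal F_l$. By Baire's theorem, it suffices to prove that each $\mathcal F_l$ has dense complement.

The approximants used for \eqref{item:smooth} are the functions $v_k$ of Proposition \ref{prop:elementary}, where $\varphi$ is fixed and $k$ is any large integer. We claim that $v_k|_{\partial\Omega}\notin\mathcal F_l$ for large $k$. If not, there are discs $f_k$ as above for a sequence $k\to\infty$. After passing to a subsequence, $f_k$ converges to a nonconstant map $f$. The bounded harmonic functions $v_k\circ f_k$ may also be assumed to converge locally uniformly to a harmonic function $U$.

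Fix $t_0$ with $f'(t_0)\neq0$. In a model chart at $f_k(t_0)$,
\[
  f_k(t_0+k^{-1/2}s)=\xi_ks+o(1)\quad\text{for }\abs s\leq1,
\]
where $\abs{\xi_k}$ is bounded above and away from zero. By parts \eqref{item:bounded} and \eqref{item:lines} of Proposition \ref{prop:transverse} and Cauchy's estimates, there are points $t_k\to t_0$ for which $\abs{p_1(f_k(t_k))}_k$ is bounded above and away from zero. The last assertion of Proposition \ref{prop:elementary} gives
\[
  v_k(f_k(t_k))=\varphi(f_k(t_k))+O(1/k).
\]
Thus $U(t_0)=\varphi(f(t_0))$. So $\varphi\circ f$ is harmonic where $f'\neq0$, which contradicts the strict plurisubharmonicity of $\varphi$.
\end{proof}

\section{Examples}

The first example, due to Gamelin and Sibony \cite{GaSi80}, shows the limits of Theorem \ref{thm:main3}\eqref{item:smooth}. On the unit ball of $\C^2$, let
\[
  u=\Big(\max\set{\abs{z_1}^2-\tfrac12,\abs{z_2}^2-\tfrac12,0}\Big)^2.
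\]
Near each point of the open ball, $u$ depends on at most one variable, so it is maximal. Its boundary values $(\abs{z_1}^2-\frac12)^2$ are real analytic, but $u$ is not $C^2$. Thus the boundary data must be perturbed in general, and the smooth solutions cannot be made to converge in $C^2$.

The second example concerns families of K\"ahler metrics. Let $L$ be an ample line bundle on a projective manifold $Y$ of positive dimension. Donaldson \cite{Don02} studied \eqref{eq:HCMA} on the product of $Y$ with a disc. He showed that there need not be a smooth solution that is strictly positive along the fibers. Lempert and Vivas \cite{LeVi13} found a similar obstruction for geodesics. Over the disc, smoothness can be recovered by an arbitrarily small uniform perturbation, provided that the metrics on the fibers are allowed to be semipositive.

\begin{prop}
Let $u$ be a continuous weight on the pullback of $L$ to $Y\times\overline\Delta_1$. Suppose that $u$ is plurisubharmonic and solves \eqref{eq:HCMA} on $Y\times\Delta_1$, where $n=\dim Y+1$. Then $u$ is a uniform limit of plurisubharmonic solutions that are $C^\infty$ on $Y\times\overline\Delta_1$.
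\end{prop}

\begin{proof}
For $0<s<1$, the weight $u(y,st)$ solves \eqref{eq:HCMA} on $X=Y\times\Delta_{1/s}$. It tends to $u$ uniformly on $Y\times\overline\Delta_1$ as $s\to1$. The manifold $X$ is weakly pseudoconvex. The pullback of $L$ is positive on $X$, as we see by adding $\abs t^2$ to a positive weight from $Y$. Apply Theorem \ref{thm:main1} with $E=Y\times\overline\Delta_1$.
\end{proof}

The construction does not preserve rotational symmetry in $t$, so it gives no corresponding statement for geodesics.

\end{document}
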